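\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\diff}{\mathrm{d}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\lk}{\mathrm{lk}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\wind}{\mathrm{wind}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\inter}{\mathrm{int}}
\newcommand{\sigmap}{\sigma_{\mathrm{p}}}

\begin{document}

\title[Reeb flows with bounded minimal periods]{A Reeb flow with bounded minimal periods on a closed 3-manifold is periodic or has two closed orbits}
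\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Cristofaro-Gardiner and Mazzucchelli proved that a Reeb flow on a closed connected 3-manifold is periodic as soon as its closed orbits have a common period. We show that a bound on the minimal periods is enough, except for flows with exactly two closed orbits. More precisely, a Reeb flow that is not periodic has either exactly two closed orbits or, for all large $t$, at least $ct^2$ closed orbits of minimal period between $t$ and $Ct$. In particular, the two-or-infinity conjecture holds with no assumption on the contact form or on the contact structure. The main step is a proof that every Reeb flow on a closed 3-manifold admits a Birkhoff section.
\end{abstract}

\maketitle

\section{Introduction}
\label{s:intro}

How much of the dynamics of a flow is recorded by the periods of its closed orbits? For Reeb flows in dimension 3, the periods determine whether the whole flow is periodic. In this paper we show that very coarse information on them already does.

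Throughout, $Y$ is a closed connected 3-manifold and $\lambda$ is a smooth contact form on it. We orient $Y$ by $\lambda\wedge\diff\lambda$, and write $\xi=\ker\lambda$. The Reeb vector field $R$ is defined by $\lambda(R)=1$ and $\diff\lambda(R,\cdot)=0$. A \textbf{closed orbit} is an embedded circle $\gamma\subset Y$ tangent to $R$, so iterates are never counted, and $T_\gamma$ denotes its minimal period. The numbers $T_\gamma$ form the \textbf{prime action spectrum} $\sigmap(Y,\lambda)$. The form $\lambda$ is \textbf{Besse} if all its orbits are closed. In that case the flow is periodic, by a theorem of Wadsley \cite{Wad}.

Cristofaro-Gardiner and Mazzucchelli \cite[Theorem~1.1]{CGM} proved that $\lambda$ is Besse if and only if its closed orbits have a common period, and also if and only if its spectrum has rank 1, meaning that $\sigmap(Y,\lambda)\subset T\N$ for some $T>0$. Both criteria are arithmetic. Neither says anything about a flow whose minimal periods are $1$, $\sqrt2$ and $\sqrt3$, or form an infinite subset of $[1,2]$. We will see that no such flow exists.

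\subsection{Setup and main results}

Our main result is the following trichotomy.

\begin{thm}
\label{t:main}
Let $\lambda$ be a contact form on a closed connected 3-manifold $Y$. Exactly one of the following holds.
\begin{itemize}
\item[(i)] The form $\lambda$ is Besse.
\item[(ii)] There are exactly two closed orbits, and the ratio of their minimal periods is irrational.
\item[(iii)] There are constants $c>0$ and $C>1$ such that, for every large enough $t$, at least $ct^2$ closed orbits have minimal period in $[t,Ct]$.
\end{itemize}
\end{thm}

Case (ii) occurs on the boundaries of irrational ellipsoids in $\C^2$, and it forces $Y$ to be a sphere or a lens space \cite{CGHHL1}. We call $\sigmap(Y,\lambda)$ \textbf{exceptional} when it consists of two numbers with irrational ratio. Outside of this case, the common period in the theorem of Cristofaro-Gardiner and Mazzucchelli can be replaced by a bound, or by even less.

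\begin{cor}
\label{c:Besse}
The following conditions are equivalent.
\begin{itemize}
\item[(i)] The form $\lambda$ is Besse.
\item[(ii)] The set $\sigmap(Y,\lambda)$ is bounded and not exceptional.
\item[(iii)] The set $\sigmap(Y,\lambda)$ is not exceptional and, for each $C>1$, it misses $[t,Ct]$ for arbitrarily large values of $t$.
\end{itemize}
\end{cor}

\begin{proof}
Wadsley's theorem gives (i)$\Rightarrow$(ii), and (ii)$\Rightarrow$(iii) is clear. Condition (iii) excludes the last two cases of Theorem~\ref{t:main}.
\end{proof}

\begin{cor}
\label{c:two}
Every Reeb flow on a closed connected 3-manifold has either two or infinitely many closed orbits. In the second case, the number of closed orbits of minimal period at most $t$ grows at least quadratically in $t$.
\hfill\qed
\end{cor}

The first assertion is the two-or-infinity conjecture. It was known for nondegenerate contact forms, by Colin--Dehornoy--Rechtman \cite{CDR}, and when $c_1(\xi)$ is torsion, by Cristofaro-Gardiner--Hryniewicz--Hutchings--Liu \cite{CGHHL2}; see the survey \cite{Hut26}. The quadratic growth was conjectured by Hryniewicz \cite[Conjecture~1.7]{Alb}.

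We deduce Theorem~\ref{t:main} from a structural result. A \textbf{Birkhoff section} is an immersed compact surface in $Y$ whose boundary covers a union of closed orbits, whose interior is embedded and transverse to $R$, and which meets every orbit segment of some fixed length.

\begin{thm}
\label{t:Birkhoff}
Every Reeb flow on a closed connected 3-manifold admits a Birkhoff section.
\end{thm}

\begin{rem}
Our methods are three-dimensional, and leave open the question in \cite{CGM} about higher dimensions; see \cite{GGM} for criteria in terms of spectral invariants. We use the rank 1 criterion of \cite{CGM} for the irrationality in case (ii), and do not reprove it. We do not know whether, in case (iii), the set $\sigmap(Y,\lambda)\setminus T\N$ is unbounded for every $T>0$.
\end{rem}

\subsection{Finsler geometry}

The geodesic flow of a closed connected Finsler surface is a Reeb flow on the unit tangent bundle. Its closed orbits are the oriented prime closed geodesics. Hence Theorem~\ref{t:main} has the following consequence.

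\begin{cor}
\label{c:Finsler}
On a closed connected Finsler surface, either all geodesics are closed, or there are exactly two oriented prime closed geodesics, or the number of prime closed geodesics of length at most $t$ grows at least quadratically in $t$. If the metric is reversible and its prime closed geodesics have bounded length, then all geodesics are closed.
\end{cor}

\begin{proof}
For a reversible metric, a closed geodesic and its reverse are distinct orbits with the same period. This excludes case (ii) of Theorem~\ref{t:main}.
\end{proof}

For reversible metrics on $S^2$, the quadratic growth is due to Albach \cite{Alb}.

\subsection{Relationship with previous work and organization of the paper}

The use of holomorphic curves to build surfaces of section for Reeb flows goes back to Hofer--Wysocki--Zehnder \cite{HWZ98,HWZ03}. Nondegenerate Reeb flows are carried by broken book decompositions \cite{CDR}. Birkhoff sections were known to exist for generic contact forms, by Contreras--Mazzucchelli \cite{CM} and Colin--Dehornoy--Hryniewicz--Rechtman \cite{CDHR}. Like \cite{CDHR}, we use the theory of Schwartzman, Fried and Sullivan \cite{Sch,Fri,Sul,Hry}, together with linking numbers of invariant measures in the spirit of Ghys \cite{Ghy}. This reduces Theorem~\ref{t:Birkhoff} to showing that every null-homologous invariant measure links non-trivially with some combination of closed orbits.

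The difficulty is that a holomorphic curve through a point of a closed orbit may just be the cylinder over that orbit. We overcome it with Hutchings' elementary spectral invariants \cite{Hut22}, which provide curves through $k$ prescribed points with action $o(k)$. If the $k$ points lie over one flow box, trivial cylinders cost too much action to account for all of them. This remains true when the points collide along a holomorphic disk transverse to a closed orbit. Comparing the action with the length of a flow box is an idea from \cite{CGH,CGM}, and the colliding points are akin to the tangency constraints of McDuff--Siegel \cite{MS}. Hutchings \cite{Hut25} used the same invariants in a different way to find closed orbits crossing a given surface.

The passage from Birkhoff sections to Theorem~\ref{t:main} follows known lines. It relies on Le Calvez's extension \cite{LC06} of a theorem of Franks--Handel \cite{FH}. The treatment of Dehn twists is modeled on \cite{LC22}, and related arguments appear in \cite{CDR,Alb}.

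Section~\ref{s:curves} recalls what we need about holomorphic curves and carries out the flow box argument. Section~\ref{s:linking} studies linking numbers. We prove Theorem~\ref{t:Birkhoff} in Section~\ref{s:Birkhoff}, and Theorem~\ref{t:main} in Section~\ref{s:surfaces}. Appendix~\ref{a:perturb} contains two perturbation lemmas.

\section{Holomorphic curves over a flow box}
\label{s:curves}

\subsection{Holomorphic currents}

Assume for the moment that $\lambda$ is nondegenerate: no iterate of the linearized return map of a closed orbit has the eigenvalue 1. Let $s$ be the first coordinate on $\R\times Y$. An almost complex structure $J$ on $\R\times Y$ is \textbf{compatible} with $\lambda$ if it is $\R$-invariant, $J\partial_s=R$, $J\xi=\xi$, and $\diff\lambda(v,Jv)>0$ for all non-zero $v\in\xi$.

A \textbf{curve} is a somewhere injective $J$-holomorphic map from a connected punctured closed Riemann surface to $\R\times Y$, asymptotic at each puncture to a cover of a closed orbit as $s\to+\infty$ or $s\to-\infty$. It is \textbf{trivial} if it is the cylinder $\R\times\gamma$ over a closed orbit. A \textbf{current} $\CC$ is a finite sum of curves, its components, with positive integer coefficients. Let $m_\gamma^+$ and $m_\gamma^-$ be the total multiplicities of its positive and negative ends at $\gamma$. The action and the boundary of $\CC$ are
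\[
\A(\CC)=\sum_\gamma m_\gamma^+T_\gamma,
\qquad
\partial\CC=\sum_\gamma(m_\gamma^+-m_\gamma^-)\gamma .
\]
The forms $\diff\lambda$ and $\diff s\wedge\lambda$ are non-negative on $\CC$. Stokes' theorem gives
\begin{equation}
\label{e:Stokes}
\sum_\gamma m_\gamma^-T_\gamma\leq\A(\CC),
\qquad
\int_\CC\diff\lambda\leq\A(\CC),
\qquad
\int_{\CC\cap\{|s|<1\}}\diff s\wedge\lambda\leq2\A(\CC).
\end{equation}

We need the following form of Gromov compactness, which requires no genus bound; see \cite[Lemma~5.11]{Hut14}.

\begin{thm}
\label{t:compactness}
Fix a nondegenerate $\lambda$ and a compatible $J$. Any sequence of currents of action at most $A$ has a subsequence that converges on compact sets to a current of action at most $A$.
\hfill\qed
\end{thm}

\subsection{Point constraints}

From now on $\lambda$ is allowed to be degenerate.

\begin{thm}[Hutchings \cite{Hut22}]
\label{t:Hutchings}
There is a sequence $A_k$ with $A_k/k\to0$ and the following property. For every nondegenerate form $\lambda'=e^b\lambda$ with $|b|\leq1$, every $J$ compatible with $\lambda'$, and any $k$ distinct points of $\R\times Y$, some current of action at most $A_k$ passes through these points.
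\end{thm}

\begin{proof}
We explain how to read this from \cite{Hut22}. By Definition~4.1 and Equation~(3.1) there, the invariant $c_k(Y,\lambda')$ is a supremum over all $r>0$, all cobordism-compatible almost complex structures on the completion of $[-r,0]\times Y$, and all $k$-tuples of distinct points in $[-r,0]\times Y$. The quantity being maximized is the infimum of the action of possibly disconnected holomorphic curves through the points. Our $J$ and our points are of this kind after a reparametrization of the $s$-axis. The monotonicity and conformality properties in \cite{Hut22} give $c_k(Y,\lambda')\leq e\,c_k(Y,\lambda)$. The Weyl law proved there, which rests on \cite{CGHR}, says that $c_k(Y,\lambda)^2/k\to2\int_Y\lambda\wedge\diff\lambda$. So we can take $A_k=e\,c_k(Y,\lambda)+1$.
\end{proof}

\subsection{Crossing a flow box}
\label{ss:box}

A \textbf{Darboux box} is a subset
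\[
K=\{(t,w)\in\R\times\C\ |\ |t|\leq\ell,\ |w|\leq\rho\}
\]
of a chart of $Y$ in which $\lambda=\diff t+\frac12(x\,\diff y-y\,\diff x)$, where $w=x+iy$. In it, $R=\partial_t$. Every point of $Y$ is the center of such a box. Given $K$, we fix $k$ and $A$ such that
\begin{equation}
\label{e:k}
A:=A_k<2\ell k,
\end{equation}
and we set
\[
\UU:=\big\{e^b\lambda\ \big|\ b\in C^\infty(Y),\ |b|<1,\ b|_K\equiv0\big\}.
\]
For $\lambda'\in\UU$ we only use compatible almost complex structures $J$ such that $\diff w\circ J=i\,\diff w$ on $\xi|_K$. A direct computation shows that
\[
z:=s-\tfrac14|w|^2+it
\qquad\text{and}\qquad w
\]
are then holomorphic coordinates on $\Omega:=(-1,1)\times\inter(K)$. They do not depend on $\lambda'$ or $J$. We write $E_c:=\{w=c\}\cap\Omega$ for the strip over a flow line of $K$.

A current restricts to an effective divisor of $\Omega$. For currents of action at most $A$, these divisors have uniformly bounded area by \eqref{e:Stokes}. We use two classical facts, for which we refer to \cite[Sections~12, 15 and~16]{Chi}.
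\begin{itemize}
\item A sequence $D_n$ of effective divisors of bounded area has a subsequence converging to an effective divisor $D$, both as currents and as sets.
\item Suppose that a holomorphic disk $E$ meets $D$ at an isolated point with multiplicity $m$, and that disks $E_n$ converge to $E$. Then, for large $n$, the intersection $D_n\cap E_n$ is finite near that point and has total multiplicity $m$ there.
\end{itemize}
Each strip satisfies $\int_{E_c}\diff s\wedge\lambda=4\ell$. So \eqref{e:Stokes} and \eqref{e:k} imply:
\begin{equation}
\label{e:strips}
\begin{minipage}{0.82\textwidth}
a limit in $\Omega$ of currents of action at most $A$ contains fewer than $k$ strips $E_c$, counted with multiplicity.
\end{minipage}
\end{equation}

The next lemma applies, in particular, when $E_c$ lies over a closed orbit.

\begin{lem}
\label{l:point}
Let $\lambda'\in\UU$ be nondegenerate and $|c|<\rho$. Some current of action at most $A$ has a non-trivial component that meets $E_c$.
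\end{lem}

\begin{proof}
Let $p\in E_c$ be the point with $s=t=0$, and let $E$ be a small disk around $p$ in the line $\{z=z(p)\}$. For each $n$, choose $k$ distinct points of $E$ within distance $1/n$ of $p$. Theorem~\ref{t:Hutchings} gives a current $\CC_n$ of action at most $A$ through them. By Theorem~\ref{t:compactness}, a subsequence converges to a current $\CC$ of action at most $A$.

Either $\CC$ contains $E$, or it meets $E$ at $p$ with multiplicity at least $k$. The strip $E_c$ is transverse to $E$ and, by \eqref{e:strips}, appears in $\CC$ with multiplicity less than $k$. In both cases $\CC$ has a local branch through $p$ other than $E_c$. This branch belongs to a non-trivial component.
\end{proof}

\begin{lem}
\label{l:disk}
Let $w_1,\dots,w_k$ be distinct points with $|w_i|<\rho$. There is $\delta>0$ with the following property. For every nondegenerate $\lambda'\in\UU$ there are a current of action at most $A$ and an index $i$ such that every strip $E_c$ with $|c-w_i|<\delta$ meets a non-trivial component of the current.
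\end{lem}

\begin{proof}
Let $p_i\in E_{w_i}$ be the point with $s=t=0$. We use the currents through $p_1,\dots,p_k$ given by Theorem~\ref{t:Hutchings}. Suppose that no $\delta$ works. Then there are such currents $\CC_n$, for forms $\lambda_n\in\UU$, and for each $i$ a sequence $c_{n,i}\to w_i$, such that no non-trivial component of $\CC_n$ meets $E_{c_{n,i}}$.

A subsequence of $\CC_n\cap\Omega$ converges to a divisor $D$ containing all the $p_i$. By \eqref{e:strips}, some strip $E_{w_i}$ is not contained in $D$, so $p_i$ is an isolated point of $D\cap E_{w_i}$. For large $n$, the set $\CC_n\cap E_{c_{n,i}}$ therefore has an isolated point. Such a point lies on a non-trivial component, which is a contradiction.
\end{proof}

\section{Linking numbers of invariant measures}
\label{s:linking}

\subsection{Definition}

Let $L$ be a finite union of closed orbits. Near each $\gamma\subset L$ we use oriented coordinates $(t,w)$, with $t\in\R/T_\gamma\Z$ and $w$ in a disk of $\C$, such that $\gamma=\{w=0\}$ and $R=\partial_t$ along $\gamma$. Passing to polar coordinates in $w$ replaces $\gamma$ by a torus of normal directions. The result is the \textbf{blow-up} $Y_L$, a compact manifold with boundary whose interior is $Y\setminus L$.

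The field $R$ extends smoothly to $Y_L$. On the torus over $\gamma$ it generates the action of the linearized flow on directions, which permutes the meridians $\{t=\mathrm{const}\}$. Let $\theta_\gamma\in\R$ be its rotation number, in turns per period. The longitude of $\gamma$ is the class of a circle $\{w=\mathrm{const}\}$.

All our measures are finite and non-negative. An invariant measure $\hat\mu$ on $Y_L$ has a homology class in $H_1(Y_L;\R)$, whose pairing with a closed 1-form $\beta$ is $\int\beta(R)\,\diff\hat\mu$. Every invariant measure of mass $T_\gamma$ on the torus over $\gamma$ has the class
\begin{equation}
\label{e:torus}
[\text{longitude}]+\theta_\gamma[\text{meridian}].
\end{equation}
Hence an invariant measure $\mu$ on $Y$ lifts to $Y_L$, and all its invariant lifts have the same class $[\mu]_L$. We write $[\mu]\in H_1(Y;\R)$ when $L=\varnothing$, and call $\mu$ \textbf{null-homologous} when $[\mu]=0$. We denote by $\mu_\Gamma$ the invariant measure of mass $T_\Gamma$ on a closed orbit $\Gamma$. Finite sums $\sum m_\Gamma\mu_\Gamma$ with $m_\Gamma>0$ are called \textbf{periodic}.

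A \textbf{null chain} is a finite formal sum $a=\sum a_\gamma\gamma$ of closed orbits, with coefficients in $\Z$, that vanishes in $H_1(Y;\R)$. We set $\|a\|:=\sum|a_\gamma|T_\gamma$. If $L$ contains the orbits of $a$, there is a class $y\in H^1(Y_L;\R)$ that takes the value $a_\gamma$ on the meridian of each $\gamma\subset L$. It is unique modulo $H^1(Y;\R)$. For a null-homologous invariant measure $\mu$, the \textbf{linking number}
\[
\lk(a,\mu):=\langle y,[\mu]_L\rangle
\]
is therefore independent of $y$, and of $L$.

\subsection{Positivity}

The boundary of a current $\CC$ is a null chain, and $\|\partial\CC\|\leq2\A(\CC)$ by \eqref{e:Stokes}. The next lemma is a version of positivity of intersections for punctured curves; compare \cite{Sie}.

\begin{lem}
\label{l:positivity}
Let $\lambda$ be nondegenerate, $\CC$ a current, and $\CC'$ the union of its non-trivial components. For every null-homologous periodic measure $\mu=\sum m_\Gamma\mu_\Gamma$,
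\[
\lk(\partial\CC,\mu)\geq\sum_\Gamma m_\Gamma\,\#\big(\CC'\cap(\R\times\Gamma)\big).
\]
\end{lem}

\begin{proof}
Trivial cylinders have zero boundary, so by additivity we may assume that $\CC$ is a single non-trivial curve. Let $L$ contain the orbits of $\mu$ and those at the ends of $\CC$. Intersection with the projection of $\CC$ to $Y$ defines a class $y\in H^1(Y_L;\R)$, whose value on the meridian of $\gamma$ is $m^+_\gamma-m^-_\gamma$.

Fix an orbit $\Gamma$ of $\mu$. Let $e$ be an end of $\CC$ at the $d_e$-fold cover of $\Gamma$. Its slices at large $|s|$ are disjoint from $\Gamma$, and wind $\wind(e)$ times around it in the coordinate $w$. The winding bounds of Hofer--Wysocki--Zehnder \cite{HWZ95} (see also \cite[Section~5.1]{Hut14}) say that
\[
\wind(e)\leq\lfloor d_e\theta_\Gamma\rfloor\ \text{ if $e$ is positive},
\qquad
\wind(e)\geq\lceil d_e\theta_\Gamma\rceil\ \text{ if $e$ is negative}.
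\]
Let $I$ be the algebraic intersection number of $\CC$ and $\R\times\Gamma$. Truncate $\CC$ far along its ends, and push $\Gamma$ to a longitude that lies outside the resulting boundary braids. The annulus swept out crosses the slice of each end $e$ algebraically $\wind(e)$ times. Hence
\[
y(\text{longitude})=I-\sum_{e\text{ pos.}}\wind(e)+\sum_{e\text{ neg.}}\wind(e).
\]
By \eqref{e:torus},
\[
\langle y,[\mu_\Gamma]_L\rangle
=I+\sum_{e\text{ pos.}}\big(d_e\theta_\Gamma-\wind(e)\big)
+\sum_{e\text{ neg.}}\big(\wind(e)-d_e\theta_\Gamma\big)\geq I .
\]
Every point of $\CC\cap(\R\times\Gamma)$ contributes at least 1 to $I$.
\end{proof}

\subsection{Continuity}

Fix $A>0$. Let $P\subset Y$ be the union of the closed orbits of $\lambda$ with minimal period at most $2A$; it is compact. For a null-homologous invariant measure $\mu$, set
\[
\GG(\lambda,\mu):=\sup\big\{\lk(a,\mu)\ \big|\ a\text{ a null chain with }\|a\|\leq2A\big\}.
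\]

\begin{lem}
\label{l:continuity}
Let $\lambda_n=e^{b_n}\lambda$ be contact forms whose Reeb vector fields $R_n$ converge to $R$ in $C^0$ on $Y$, and in $C^1$ on a neighborhood of $P$. Let $\mu_n$ be null-homologous $R_n$-invariant measures converging weakly to $\mu$. Then
\[
\GG(\lambda,\mu)\geq\limsup_{n\to\infty}\GG(\lambda_n,\mu_n).
\]
Moreover, for each null chain $a$ of $\lambda$, the function $\lk(a,\cdot)$ is weakly continuous on null-homologous $R$-invariant measures.
\end{lem}

\begin{proof}
The measure $\mu$ is $R$-invariant and null-homologous. Let $a_n$ be null chains of $\lambda_n$ with $\|a_n\|\leq2A$. Periods are uniformly bounded from below. So, after passing to a subsequence,
\[
a_n=\sum_{j=1}^Ne_j\gamma_{n,j},
\]
where $N$ and the $e_j$ are fixed, and $\gamma_{n,j}$ converges in $C^1$ to the $d_j$-fold cover of a closed orbit $\gamma_j\subset P$. The $\gamma_j$ need not be distinct. The sum $a:=\sum e_jd_j\gamma_j$ is a null chain with $\|a\|\leq2A$. We will show that $\lk(a_n,\mu_n)\to\lk(a,\mu)$. This gives the first assertion, and constant sequences $\lambda_n$, $a_n$ give the second.

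Put $L:=\bigcup\gamma_j$, $L_n:=\bigcup\gamma_{n,j}$ and $M:=\sum|e_j|d_j$, and fix $\epsilon>0$. Near $\gamma\subset L$, write
\[
\frac{R}{\diff t(R)}=\partial_t+X(t,w),\qquad
\frac{R_n}{\diff t(R_n)}=\partial_t+X_n(t,w),\qquad
B(t):=\partial_wX(t,0).
\]
On the torus over $\gamma$, take a closed 1-form that has period 1 on the meridian and annihilates the class \eqref{e:torus}. Its integral against any invariant measure of the torus vanishes. So its average along the flow over a long time is a cohomologous form $\vartheta$ with $|\vartheta(R)|\leq\epsilon$ on the torus. We regard $\vartheta$ as a form on $\R/T_\gamma\Z\times(\C\setminus\{0\})$, invariant under dilations of the second factor. By homogeneity there is $\kappa>0$ such that
\begin{equation}
\label{e:angle}
|\vartheta_{(t,u)}(\partial_t+v)|\leq2\epsilon
\qquad\text{whenever }|v-B(t)u|\leq\kappa|u| .
\end{equation}
Choose $r>0$ so small that the tubes $\{|w|\leq r\}$ are disjoint and that, on them and for all large $n$,
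\[
\|\partial_wX-B\|\leq\kappa,\qquad\|\partial_wX_n-B\|\leq\kappa,\qquad
0<\diff t(R),\ \diff t(R_n)\leq2 .
\]

Represent a class $y$ associated with $a$ by a closed form $\beta$ equal to $a_\gamma\vartheta+c_\gamma\diff t$ on each punctured tube, where the $c_\gamma$ are constants. Let $\chi$ be a cutoff function that vanishes for $|w|\leq r/4$ and equals 1 for $|w|\geq r/2$. Define a continuous function $h$ on $Y$ by $h=\beta(R)$ outside the tubes and
\[
h=\chi\,a_\gamma\vartheta(R)+c_\gamma\diff t(R)
\]
inside them. By \eqref{e:angle}, $|\beta(R)-h|\leq4M\epsilon$ on $Y_L$.

For large $n$, the orbit $\gamma_{n,j}$ is a braid with $d_j$ strands $w=w_{j,i}(t)$, which tend to zero in $C^1$. Let $\vartheta_{j,i}$ be the pull-back of $\vartheta$ by the locally defined map $(t,w)\mapsto(t,w-w_{j,i}(t))$. The sum
\[
\vartheta_n:=\sum_{j:\,\gamma_j=\gamma}e_j\sum_{i=1}^{d_j}\vartheta_{j,i}
\]
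is a well-defined closed form on the tube minus $L_n$. It extends to the blow-up along $L_n$, and has period $e_j$ on the meridian of $\gamma_{n,j}$. The strands are tangent to $R_n$. So we can apply \eqref{e:angle} with $u=w-w_{j,i}(t)$ and $v=X_n(t,w)-X_n(t,w_{j,i}(t))$, and obtain
\[
|\vartheta_n(R_n)|\leq4M\epsilon .
\]
On the shell $\{r/2\leq|w|\leq r\}$, the form $\vartheta_n-a_\gamma\vartheta$ tends to zero uniformly. It is exact there, as one sees by shrinking the strands to $w=0$. So it has a primitive that tends to zero in $C^1$. Cutting off this primitive, we get a closed form $\beta_n$ on $Y_{L_n}$ that equals $\vartheta_n+c_\gamma\diff t$ for $|w|\leq r/2$, equals $\beta$ outside the tubes, and converges uniformly to $\beta$ on the shells.

The form $\beta_n$ computes $\lk(a_n,\mu_n)$, and $|\beta_n(R_n)-h|\leq8M\epsilon+o(1)$ on $Y_{L_n}$. Since $\int h\,\diff\mu_n\to\int h\,\diff\mu$, we conclude that
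\[
\limsup_{n\to\infty}|\lk(a_n,\mu_n)-\lk(a,\mu)|\leq12M\epsilon\,\mu(Y).
\]
As $\epsilon$ was arbitrary, the lemma follows.
\end{proof}

\section{Existence of Birkhoff sections}
\label{s:Birkhoff}

The following proposition is the heart of the paper. It holds for any contact form $\lambda$.

\begin{prop}
\label{p:linking}
For every non-zero null-homologous invariant measure $\mu$, there is a null chain $a$ with $\lk(a,\mu)>0$.
\end{prop}

\begin{proof}
We will choose a Darboux box $K$, take $k$, $A$ and $\UU$ as in Section~\ref{ss:box}, and show that $\GG(\lambda,\mu)>0$ for this value of $A$.

\emph{Case 1: $\mu$ is periodic.} Let $\Gamma$ be one of its orbits, with weight $m_\Gamma$, and center $K$ at a point of $\Gamma$. Lemma~\ref{l:bumpy} provides nondegenerate forms $\lambda_n\in\UU$ converging to $\lambda$ in $C^\infty$, and null-homologous periodic measures $\mu_n\to\mu$ for them. The measure $\mu_n$ gives weight $m_\Gamma$ to an orbit $\Gamma_n$ close to $\Gamma$, which passes through $\inter(K)$. By Lemma~\ref{l:point}, some current of action at most $A$ has a non-trivial component meeting $\R\times\Gamma_n$. Lemma~\ref{l:positivity} gives $\GG(\lambda_n,\mu_n)\geq m_\Gamma$, and Lemma~\ref{l:continuity} gives $\GG(\lambda,\mu)\geq m_\Gamma$.

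\emph{Case 2: $\mu$ is not periodic.} Then $\supp(\mu)$ is not a compact 1-manifold. So we can choose $K$ such that $\supp(\mu)$ contains infinitely many flow lines of $\inter(K)$. Pick $k$ of them, $\{w=w_1\},\dots,\{w=w_k\}$, and let $\delta$ be given by Lemma~\ref{l:disk}. Choose continuous functions $f_i:Y\to[0,1/(2\ell)]$ that are supported in $\inter(K)\cap\{|w-w_i|<\delta\}$ and positive at $(0,w_i)$. The function
\[
F(\mu'):=\min_{i=1,\dots,k}\int f_i\,\diff\mu'
\]
is weakly continuous, and $F(\mu)>0$. We prove the inequality
\begin{equation}
\label{e:GF}
\GG(\lambda',\mu')\geq F(\mu')
\end{equation}
for four classes of pairs $(\lambda',\mu')$. In each, $\mu'$ is a null-homologous invariant measure of $\lambda'$.

(a) \emph{$\lambda'\in\UU$ is nondegenerate and $\mu'=\sum m_\Gamma\mu_\Gamma$ is periodic.} Take the current $\CC$ and the index $i$ from Lemma~\ref{l:disk}. Each passage of $\Gamma$ through the support of $f_i$ contributes at most 1 to $\int f_i\,\diff\mu_\Gamma$. It also yields an intersection point of $\R\times\Gamma$ with a non-trivial component of $\CC$, and different passages yield different points. By Lemma~\ref{l:positivity}, $\lk(\partial\CC,\mu')\geq\int f_i\,\diff\mu'$.

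(b) \emph{$\lambda'\in\UU$ and $\mu'$ is periodic.} Lemma~\ref{l:bumpy} approximates $(\lambda',\mu')$ by pairs of type (a). Apply Lemma~\ref{l:continuity}, with $\lambda'$ in place of $\lambda$.

(c) \emph{$\lambda'=\lambda$ and $\mu'$ is a finite sum of ergodic measures.} Lemma~\ref{l:closing} approximates $(\lambda,\mu')$ by pairs of type (b) whose Reeb vector fields converge to $R$ in $C^0$ and equal $R$ near $P$. Apply Lemma~\ref{l:continuity}.

(d) \emph{$\lambda'=\lambda$ and $\mu'=\mu$.} We use the following form of Carath\'eodory's theorem: the mean of an integrable $\R^N$-valued function on a probability space is a convex combination of finitely many of its values, which can be taken on any given set of full measure. Apply it to the ergodic decomposition of $\mu$. For any finite set of continuous functions, we get a finite sum of ergodic measures that has the same integrals against them as $\mu$, and the same homology class. Thus $\mu$ is a weak limit of measures of type (c). Apply Lemma~\ref{l:continuity} once more.

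We conclude that $\GG(\lambda,\mu)\geq F(\mu)>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:Birkhoff}]
The null-homologous invariant probability measures form a compact set. By Proposition~\ref{p:linking} and Lemma~\ref{l:continuity}, there are finitely many null chains such that each of these measures links positively with one of them. Let $L$ be the union of their orbits.

No invariant probability measure on $Y_L$ has zero class in $H_1(Y_L;\R)$. Otherwise, its projection to $Y$ would be null-homologous and would have zero linking number with all these chains. The classes of the invariant probability measures of $Y_L$ thus form a compact convex set that misses the origin. So some $y\in H^1(Y_L;\R)$ is positive on all of them. This condition is open, so we can take $y$ to be integral.

If $y$ vanishes on the meridian of some $\gamma\subset L$, then $y$ extends across $\gamma$. It remains positive on invariant measures, because these lift to $Y_L$. After removing such orbits from $L$ and rescaling $y$, we may assume that $y$ is primitive and non-zero on every meridian.

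Represent $y$ by a closed form with constant coefficients on each boundary torus, and let $\beta$ be its average along the flow over a long time. Since $y$ is positive on all invariant probability measures, $\beta(R)>0$ everywhere. The flow permutes the meridians and preserves their orientations, so $\beta$ is also nowhere zero on them. Hence $\beta=\diff\pi$ for a fibration
\begin{equation}
\label{e:fibration}
\pi:Y_L\to\R/\Z,\qquad\diff\pi(R)>0,
\end{equation}
whose fibers are connected because $y$ is primitive. The fiber $S=\pi^{-1}(0)$ is a compact surface, transverse to $R$, that meets every orbit of $Y_L$ within bounded time. The differential of the projection $Y_L\to Y$ has a kernel only at boundary points, where it is the meridian direction. This direction is not tangent to $S$. So $S$ projects to an immersed surface, which is a Birkhoff section.
\end{proof}

\section{Birkhoff sections and minimal periods}
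\label{s:surfaces}

\subsection{The return map}

Consider a fibration as in \eqref{e:fibration}, with connected fiber $S$. Let $f:S\to S$ be the first return map and $\tau:S\to(0,\infty)$ the return time; both are smooth. We still write $\lambda$ for the pull-back of the contact form to $S$. Then $\diff\lambda$ is an area form on $\inter(S)$, and $f^*\lambda-\lambda=\diff\tau$. In particular,
\begin{equation}
\label{e:exact}
g^*\lambda-\lambda\ \text{ is exact for every iterate }g=f^q.
\end{equation}
Periodic orbits of $f$ in $\inter(S)$ correspond to closed Reeb orbits outside $L$. An orbit of minimal period $n$ gives a Reeb orbit of minimal period between $n\min\tau$ and $n\max\tau$.

We may always add a closed orbit to $L$ and pull back $\pi$. This blows up $S$ along the corresponding periodic orbit of $f$. We denote by $\Mod(S)$ the mapping class group, where isotopies need not fix the boundary pointwise.

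\subsection{Mapping classes of infinite order}

We use the topological Poincar\'e--Birkhoff theorem in the form stated in \cite[Section~2.2]{GLP}. Let $h$ be a homeomorphism of a closed annulus, isotopic to the identity, such that every essential simple loop in the interior meets its image. Suppose that two fixed points have rotation numbers $\rho_1<\rho_2$ for some lift of $h$. Then every reduced fraction $p/n\in(\rho_1,\rho_2)$ is the rotation number of a periodic orbit of period $n$.

\begin{lem}
\label{l:infinite}
If $\chi(S)<0$ and $f$ has infinite order in $\Mod(S)$, then case $\mathrm{(iii)}$ of Theorem~\ref{t:main} holds.
\end{lem}

\begin{proof}
By the Nielsen--Thurston classification \cite[Chapter~13]{FM}, some iterate $g=f^q$ is isotopic to a map $\Phi$ of one of two kinds. Either $\Phi$ is pseudo-Anosov on an invariant subsurface, or it is a non-empty product of non-zero powers of Dehn twists along disjoint, pairwise non-isotopic, essential and non-peripheral curves.

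We claim that, for all large $n$, the map $g$ has at least $\varphi(n)$ orbits of minimal period $n$ in $\inter(S)$, where $\varphi$ is Euler's function. The claim implies the lemma. Indeed, $\sum_{N\leq n\leq2N}\varphi(n)$ is at least a positive constant times $N^2$. Each closed Reeb orbit accounts for at most $q$ of these orbits of $g$, and its minimal period lies in $[N\min\tau,\,2Nq\max\tau]$.

In the pseudo-Anosov case, $\Phi$ has exponentially many orbits of minimal period $n$ in the interior of the subsurface. They persist under isotopy, as distinct orbits with the same minimal period \cite{AF,Boy}. The periodic points of $g$ on $\partial S$ have bounded periods, so the claim follows.

In the other case, equip $S$ with a hyperbolic metric with geodesic boundary. Its universal cover $\tilde S$, together with the limit set, is a closed disk $D$. Every lift of a homeomorphism of $S$ extends to $D$, and its action on the limit set does not change under isotopy; see \cite{HT}. Choose a twisting curve. Let $Q$ be a primitive deck transformation corresponding to it, and let $Z\subset\partial D$ be the pair of endpoints of its axis.

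Some lift of $\Phi$ commutes with $Q$, is the identity on the region adjacent to one side of the lifted twisting annulus, and equals $Q^m$, with $m\neq0$, on the region adjacent to the other side. Replacing $Q$ by its inverse if needed, we assume that $m\geq1$. Let $\tilde g$ be the corresponding lift of $g$. It induces a homeomorphism $h$ of the closed annulus $(D\setminus Z)/Q$. The two regions cover subsurfaces of negative Euler characteristic, so they have limit points outside $Z$. These give fixed points of $h$ on the two boundary circles, with rotation numbers $0$ and $m$.

The interior of the annulus covers $\inter(S)$. Suppose that an essential simple loop in it were disjoint from its image under $h$. We could take the loop to be smooth, and the two loops would bound a region of positive $\diff\lambda$-area. This contradicts \eqref{e:exact} and Stokes' theorem. So, for coprime integers $0<p<n$, the Poincar\'e--Birkhoff theorem gives a point $\tilde x_p\in\inter(\tilde S)$ fixed by
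\[
H_p:=Q^{-p}\tilde g^{\,n}.
\]
The translation numbers of $H_p$ on the two arcs of $\partial D\setminus Z$ are $-p$ and $nm-p$. Both are non-zero, so $Z$ is the fixed point set of $H_p$ on $\partial D$. Recall also that a deck transformation preserving $Z$ is a power of $Q$.

Let $x_p\in S$ be the projection of $\tilde x_p$, and let $d$ be its minimal period under $g$, which divides $n$. Let $G$ be the lift of $g^d$ that fixes $\tilde x_p$. Then $G^{n/d}=H_p$, so $G$ commutes with $H_p$ and preserves $Z$. Therefore $G=Q^{-j}\tilde g^{\,d}$ for some $j\in\Z$, and $p=jn/d$. Since $p$ and $n$ are coprime, $d=n$.

Finally, suppose that $x_p$ and $x_{p'}$ lie on the same orbit. Then $\tilde x_{p'}=V\tilde g^{\,i}(\tilde x_p)$ for some $i$ and some deck transformation $V$. It follows that $H_{p'}=VH_pV^{-1}$, since both are lifts of $g^n$ fixing $\tilde x_{p'}$. So $V$ preserves $Z$ and is a power of $Q$. Hence $H_{p'}=H_p$ and $p'=p$. This proves the claim.
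\end{proof}

\subsection{Mapping classes of finite order}

We need the following theorem of Le Calvez \cite{LC06}; see also \cite[Theorem~1]{GLP} and the remarks after it. Consider a homeomorphism of a closed oriented surface of genus at least 2 that is isotopic to the identity and preserves a probability measure of full support with zero rotation vector. Then it is the identity, or it has periodic points of arbitrarily large minimal period.

\begin{lem}
\label{l:finite}
Assume that $\partial S$ has at least three components, and that $g=f^q$ is isotopic to the identity but not equal to it. Then $g$ has a periodic point in $\inter(S)$ that is not fixed.
\end{lem}

\begin{proof}
For a large prime $N$, some homomorphism $H_1(S;\Z)\to\Z/N\Z$ is non-zero on every boundary circle. The associated cover $S'$ has as many boundary circles as $S$, and $\chi(S')=N\chi(S)$. So its genus is at least 2 if $N$ is large. We lift to $S'$ the form $\lambda$ and an isotopy $g_t$ from the identity to $g$. It suffices to show that the lifted map, which we still call $g$, has interior periodic points of arbitrarily large minimal period.

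Collapse each boundary circle of $S'$ to a point. Then $g$ induces a homeomorphism of a closed surface $\bar S$ that is isotopic to the identity, fixes the collapsed points, and preserves the measure $\diff\lambda$. By Le Calvez's theorem, we only need to check that the rotation vector of this measure vanishes.

Every class in $H^1(\bar S;\R)$ is represented by a closed form $\beta$ on $S'$ that vanishes near the boundary. Let $u(x)$ be the integral of $\beta$ along the path $t\mapsto g_t(x)$. Then $\diff u=g^*\beta-\beta$ and $u|_{\partial S'}=0$. Up to normalization, the pairing of the rotation vector with $[\beta]$ is
\[
\int_{S'}u\,\diff\lambda
=\int_{S'}\beta\wedge\lambda-\int_{S'}g^*\beta\wedge\lambda
=\int_{S'}g^*\beta\wedge(g^*\lambda-\lambda).
\]
This is zero by \eqref{e:exact}, since $g^*\beta$ is closed and vanishes near the boundary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
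A Besse form has infinitely many closed orbits, and their minimal periods are bounded by Wadsley's theorem. So the three cases exclude one another. Assume that $\lambda$ is not Besse. By \cite[Theorem~1.1]{CGM} and \cite{CGH}, there are at least two closed orbits, and the spectrum does not have rank 1. If there are exactly two, we are thus in case (ii).

Suppose that there are at least three. Take the fibration \eqref{e:fibration}, and enlarge $L$ so that it has at least three components. Then $\partial S$ has at least three components, and $\chi(S)<0$. If $f$ has infinite order in $\Mod(S)$, Lemma~\ref{l:infinite} applies.

Otherwise, some iterate $g=f^q$ is isotopic to the identity. We have $g\neq\id$ because $\lambda$ is not Besse. By Lemma~\ref{l:finite}, $f$ has a periodic orbit $O\subset\inter(S)$ that $g$ permutes non-trivially. Add the corresponding closed Reeb orbit to $L$. The new fiber $S_O$ is the blow-up of $S$ along $O$. By the Birman exact sequence \cite[Chapter~9]{FM}, the class of $g$ in $\Mod(S_O)$ lies in the braid group of $S$ on $\#O$ strands. It is non-trivial, because it permutes $O$ non-trivially. This braid group is torsion-free, being the fundamental group of a finite-dimensional aspherical manifold. So the return map has infinite order in $\Mod(S_O)$, and Lemma~\ref{l:infinite} applies to $S_O$.
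\end{proof}

\appendix

\section{Approximation by periodic measures}
\label{a:perturb}

In this appendix $\lambda$ is any contact form on $Y$, and $K$ is a Darboux box for it. Both lemmas preserve the homology class of a measure exactly, as required by the definition of the linking number.

\begin{lem}
\label{l:bumpy}
Let $\mu=\sum m_j\mu_{\Gamma_j}$ be a periodic measure. There are functions $b_n\to0$ in $C^\infty$, vanishing on $K$, such that $e^{b_n}\lambda$ is nondegenerate and has closed orbits $\Gamma_{j,n}$ converging to $\Gamma_j$ in $C^1$. In particular, the measures $\mu_n=\sum m_j\mu_{\Gamma_{j,n}}$ converge to $\mu$, and $[\mu_n]=[\mu]$ for large $n$.
\end{lem}

\begin{proof}
Take a small Darboux box centered on $\Gamma_j$ that meets $\Gamma_j$ in a single flow line and is disjoint from $K$ and from the other orbits of $\mu$. Let $b$ be supported in this box and equal to $\chi(t)q(w)$ near $\{w=0\}$, where $\chi$ is a bump function and $q$ is a quadratic form. Then $\Gamma_j$ is still an orbit of $e^b\lambda$. As $q$ ranges over small quadratic forms, its linearized return map gets multiplied by an arbitrary element of $\mathrm{SL}(2,\R)$ close to the identity. So, after a $C^\infty$-small perturbation, none of these return maps has the eigenvalue 1.

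The orbits $\Gamma_j$ now persist under all sufficiently small perturbations. We conclude by \cite[Proposition~A.1]{CGM}, which states that $e^b\lambda$ is nondegenerate for a $C^\infty$-dense set of functions $b$ among those vanishing on a given flow box.
\end{proof}

\begin{lem}
\label{l:closing}
Let $\mu$ be a finite sum of ergodic measures, and let $P$ be a compact union of closed orbits. There are functions $b_n\to0$ in $C^1$, vanishing on $K$ and on a fixed neighborhood of $P$, and periodic measures $\mu_n$ of $e^{b_n}\lambda$, such that $[\mu_n]=[\mu]$ and $\mu_n\to\mu$ weakly. The Reeb vector fields of $e^{b_n}\lambda$ converge to $R$ in $C^0$.
\end{lem}

\begin{proof}
The last assertion follows from the $C^1$ convergence of $b_n$. Write $\mu=\mu^0+\mu^1+\dots+\mu^N$, where $\mu^0$ is periodic or zero, and $\mu^1,\dots,\mu^N$ are ergodic measures carried by pairwise disjoint invariant Borel sets $Z_1,\dots,Z_N$ of non-closed orbits. Every orbit leaves $K$. So we can find disjoint Darboux boxes $B_i$, of half-length $\eta$, that are centered at points of $\supp(\mu^i)$ and disjoint from $K\cup P\cup\supp(\mu^0)$.

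For small $r>0$, let $B_i^r:=B_i\cap\{|w|<r\}$. On this set $\mu^i=\diff t\otimes\nu_i$, where $\nu_i$ is a non-zero measure on the disk $D_i^r=B_i^r\cap\{t=0\}$. The measure $\nu_i$ has no atoms, so its mass tends to zero with $r$. Almost every $x\in D_i^r$ lies in $Z_i$ and has a first return $x'\in D_i^r$. The map $x\mapsto x'$ is injective and preserves $\nu_i$. Let $\sigma_x$ be the orbit segment from $(\eta,x)$ to $(-\eta,x')$. By ergodicity, $\mu^i|_{Y\setminus B_i^r}$ is the $\nu_i$-integral of the time measures on the segments $\sigma_x$.

Closing $\sigma_x$ by any path in $B_i^r$ gives a loop $\Gamma_x$ with a well-defined homology class. If a closed form $\beta$ on $Y$ equals $\diff h$ on $B_i$, then
\[
\int_{\Gamma_x}\beta=\int_{\sigma_x}\beta+h(\eta,x)-h(-\eta,x').
\]
Integrating in $x$ and using the invariance of $\nu_i$, we find $\int[\Gamma_x]\,\diff\nu_i(x)=[\mu^i]$.

Fix finitely many continuous test functions on $Y$. Carath\'eodory's theorem gives finitely many points $x\in D_i^r\cap Z_i$ and weights $m_x>0$ such that
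\[
\sum m_x=\nu_i(D_i^r),\qquad
\sum m_x[\Gamma_x]=[\mu^i],\qquad
\sum m_x\int_{\sigma_x}g\,\diff t=\int_{Y\setminus B_i^r}g\,\diff\mu^i
\]
for every test function $g$. We do this for each $i$. The selected segments $\sigma_x$ are pairwise disjoint.

We now choose the closing paths to be graphs $t\mapsto(t,c_x(t))$ in $B_i^r$. We require that $c_x=x'$ near $t=-\eta$, that $c_x=x$ near $t=\eta$, and that $|\dot c_x|\leq4r/\eta$. By general position, we can make these graphs disjoint from one another and, except at their own endpoints, from all the selected segments. For one such graph $c=c_x$, put $v=\partial_t+\dot c$ and $\omega=\diff x\wedge\diff y$, and define
\[
b(t,w):=\chi\big(|w-c(t)|/\varrho\big)\,
\frac{\omega(\dot c(t),w-c(t))}{1+\frac12\omega(c(t),\dot c(t))}.
\]
Here $\chi$ is a compactly supported cutoff function equal to 1 near zero, and the denominator is $\lambda(v)$. Along the graph we have $b=0$ and $\lambda(v)\,\diff b=\diff\lambda(v,\cdot)$. Hence $v$ lies in the kernel of $\diff(e^b\lambda)$.

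If $\varrho$ is small enough, the functions $b$ associated with the different graphs have disjoint supports, which avoid the segments and the other graphs. Their $C^1$ norms are $O(r)$. Let $b_r$ be their sum. All the loops $\Gamma_x$ are closed orbits of $e^{b_r}\lambda$, and so are the orbits of $\mu^0$.

The periodic measure $\mu^0+\sum m_x\mu_{\Gamma_x}$ has class $[\mu]$. Its integrals against the test functions differ from those of $\mu$ by $O\big(\sum_i\nu_i(D_i^r)\big)$. To conclude, let $r\to0$ while the test functions exhaust a countable dense subset of $C^0(Y)$ containing the constant $1$.
\end{proof}

\end{document}
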